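\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\Ent}{\mathbf H}
\newcommand{\B}{\mathcal B}
\newcommand{\Lat}{\mathcal L}
\newcommand{\Ga}{\mathcal G}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title[Improving Inequalities for Polynomial Curves]{Sharp Improving Inequalities for Discrete Polynomial Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\gamma:\Z\to\Z^d$ be a polynomial curve whose coordinates have distinct degrees, with sum $D$, and set
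\[
A_Nf(x)=\frac1N\sum_{n=1}^N f(x-\gamma(n)).
\]
For the moment curve $(n,n^2,\dots,n^k)$ of any degree $k\ge3$, we prove that
\[
\|A_N\|_{\ell^r\to\ell^s}\asymp N^{-D(\frac1r-\frac1s)}+N^{-\frac1r}+N^{-\frac1{s'}},\qquad 1\le r\le s\le\infty .
\]
This settles the $\ell^r$ improving conjecture for these curves, endpoint included. Up to a factor $N^\epsilon$, we prove the same formula for every curve of degree three. We also obtain the conjectured mapping properties of the discrete fractional integral along the cubes, and the sharp improving range for the moment curve along the primes in a progression, uniformly in the progression. The main new ingredient is an incidence bound, proved by an entropy argument modulo powers of a well chosen prime.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper determines the $\ell^r$ improving properties of a family of discrete polynomial averages. By a \emph{curve} we mean a map $\gamma=(P_1,\dots,P_d)$, where $P_j\in\Z[n]$ has degree $k_j$, and $1\le k_1<\dots<k_d$. Its \emph{degree} is $k=k_d$, which is always at least $3$ below, and its \emph{total degree} is $D=k_1+\dots+k_d$. The basic examples are a single polynomial, and the moment curve $\Gamma(n)=(n,n^2,\dots,n^k)$, for which $D=k(k+1)/2$. For $f:\Z^d\to\mathbb C$, put
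\[
A_Nf(x):=\frac1N\sum_{n=1}^Nf(x-\gamma(n)).
\]

Test $A_N$ on a box, and test $A_N$ and its adjoint on a point mass. For $1\le r\le s\le\infty$, this bounds $\|A_N\|_{\ell^r\to\ell^s}$ from below by a multiple of
\begin{equation}\label{e:B}
B_N(r,s):=N^{-D(\frac1r-\frac1s)}+N^{-\frac1r}+N^{-\frac1{s'}} .
\end{equation}
The first term is the scale free one. It is the largest when $(1/r,1/s)$ lies in the triangle $\mathcal T_D$ with vertices $(0,0)$, $(1,1)$ and $(1/r_0,1/r_0')$, where
\[
r_0:=2-\frac1D .
\]
The \emph{improving conjecture} says that \eqref{e:B} is also an upper bound, up to a factor $N^\epsilon$. This formulation is due to Dendrinos, Hughes and Vitturi \cite[Conjecture 1]{DHV}. The scale free problem for a single polynomial was posed in \cite{HLY,HKLMY}. To our knowledge, the conjecture has not been proved for any curve of degree three or more.

Our main result proves it for every moment curve, with no loss.

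\begin{thm}\label{t:main}
Let $\gamma$ be the moment curve of degree $k\ge3$ or, more generally, any curve with $2D\ge k^2+3$. For all $N\geq1$ and $1\le r\le s\le\infty$,
\[
\|A_N\|_{\ell^r\to\ell^s}\asymp_\gamma B_N(r,s).
\]
In particular, for $1\le r\le2$, the bound $\|A_N\|_{\ell^r\to\ell^{r'}}\ll N^{-D(\frac1r-\frac1{r'})}$ holds if and only if $r\ge r_0$.
\end{thm}

The second result covers all of degree three.

\begin{thm}\label{t:cubic}
If $k=3$, or if $2D\ge k^2+1$, then for all $\epsilon>0$ and $1\le r\le s\le\infty$,
\[
\|A_N\|_{\ell^r\to\ell^s}\ll_{\gamma,\epsilon}N^\epsilon B_N(r,s).
\]
If $\gamma$ is a single cubic polynomial, the factor $N^\epsilon$ can be omitted at each interior point of $\mathcal T_3$. Thus $\|A_N\|_{\ell^r\to\ell^{r'}}\ll_{\gamma,r} N^{-3(\frac1r-\frac1{r'})}$ for $\frac53<r\le2$.
\end{thm}

The problem first arose in the study of the discrete fractional integrals
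\[
J_\sigma f(x):=\sum_{n=1}^\infty\frac{f(x-\gamma(n))}{n^\sigma},\qquad 0<\sigma<1,
\]
by Stein and Wainger \cite{SW1,SW2}. The expected bounds for $\gamma(n)=n^k$ are recorded in \cite[Conjecture 1]{Pierce}. The next theorem contains the case $k=3$ of that conjecture.

\begin{thm}\label{t:fractional}
Let $\gamma$ be a cubic polynomial, or a curve as in Theorem \ref{t:main}. Then $J_\sigma$ is bounded from $\ell^r$ to $\ell^s$ if and only if
\begin{equation}\label{e:frac}
\frac1s\le\frac1r-\frac{1-\sigma}D,\qquad \frac1s<\sigma,\qquad\frac1r>1-\sigma .
\end{equation}
\end{thm}

Our starting point was the paper of Giannitsi, Lacey, Mousavi and Rahimi \cite{GLMR}. For $\gamma(n)=n$, they prove improving inequalities for
\[
A_{N,y,b}f(x):=\frac{\phi(y)}N\sum_{\substack{n<N\\ n\equiv b\bmod y}}\Lambda(n)f(x-\gamma(n)),\qquad (b,y)=1,
\]
which are uniform in the progression once $N>\exp(Cy^\delta)$. We obtain the analogue in each degree $k\ge3$, in the sharp range of $r$, and for much shorter progressions.

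\begin{thm}\label{t:primes}
Let $\gamma$ be the moment curve of degree $k\ge3$, let $r_0<r\le2$, and let $\delta>0$. For all $N\ge y^{1+\delta}$ and $(b,y)=1$,
\[
\|A_{N,y,b}f\|_{\ell^{r'}}\ll_{k,r,\delta}\Bigl(\frac yN\Bigr)^{D(\frac1r-\frac1{r'})}\|f\|_{\ell^r}.
\]
With $y=1$, the same holds for any cubic polynomial $\gamma$, with a constant depending on $\gamma$. In both cases the inequality fails for $r\le r_0$.
\end{thm}

The usual route to such inequalities combines the Hausdorff--Young inequality with a mean value estimate for Weyl sums. Even with an optimal mean value estimate, it stops at $r=4D/(2D+1)>r_0$. We use positivity instead, and estimate the number of incidences
\[
I(E,F):=\#\{(x,n):x\in E,\ 1\le n\le N,\ x+\gamma(n)\in F\}=N\langle A_N\one_E,\one_F\rangle .
\]

\begin{thm}\label{t:incidence}
For every curve $\gamma$, all finite $E,F\subset\Z^d$, and all $\epsilon>0$,
\begin{equation}\label{e:incidence}
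I(E,F)\ll_{\gamma,\epsilon}N^\epsilon\Bigl(N^{D+1}\eta^{\frac12+\frac1{2k^2}}+|E|+|F|\Bigr),\qquad \eta:=\frac{|E||F|}{N^{2D}} .
\end{equation}
\end{thm}

The improving conjecture asks for this bound with $2D-1$ in place of $k^2$, when $\eta\le1$. For the moment curve, $2D-1=k^2+k-1$. So Theorem \ref{t:incidence} has a power to spare, and this is what yields the endpoint.

To prove it, we regard the incidences as the edges of a graph, labelled by $n$. As in Linnik's $p$-adic approach to Vinogradov's mean value, we fix the label modulo a prime power $q$. The graph then falls into pieces, which are graphs of the same kind at scale $N/q$. An entropy inequality shows that the number of pieces makes up for the drop in the degrees. The prime is chosen anew at each step, so that edges with a common end rarely have congruent labels. This supplies all the transversality that is needed. Neither decoupling nor Vinogradov's mean value theorem is used. For a single cubic, the same choice of a prime is combined with one differencing step. The circle method enters only for nearly dense sets, where it removes the factor $N^\epsilon$.

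\smallskip
The fractional integral along the squares was settled by Stein and Wainger \cite{SW1,SW2}, Oberlin \cite{Oberlin}, and Ionescu and Wainger \cite{IW}. Partial results in higher degree are due to Pierce \cite{Pierce} and Kim \cite{Kim}. The sharp improving range is known for quadratic polynomials \cite{HLY,HKLMY} and paraboloids \cite{DDL}, and Han and Yang \cite{HY} recently reached the sharp endpoint for spheres. For the primes see \cite{HKLY,LMR,GLMR}, and for their squares see \cite{Mousavi}. In degree $k\ge3$, the closest work is that of Han, Kova\v c, Lacey, Madrid and Yang \cite{HKLMY}. They deduce from Vinogradov's mean value theorem \cite{BDG,Wooley} the scale free bound for $r>2-2/(k^2+k+1)$, for the moment curve and for single polynomials. When $k=3$ this is $r>24/13$, against the sharp indices $11/6$ and $5/3$ above. Optimal bounds in parts of the region outside $\mathcal T_D$ were found in \cite{DHV,Hughes}, using the method of refinements of Christ \cite{Christ}.

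\smallskip
In \S\ref{s:prelim} we make some reductions and prove an entropy inequality. The incidence bounds are proved in \S\ref{s:inc}, which is the core of the paper. The High and Low decomposition of the multiplier is the subject of \S\ref{s:HiLo}. The theorems on operators are deduced in \S\ref{s:proof}.

\section{Preliminaries}\label{s:prelim}

Constants implied by $\ll$, $\asymp$ and $O(\cdot)$ may depend on the curve, the exponents, and $\epsilon$. The number $\epsilon>0$ is arbitrarily small, and may change between lines. We can always assume that $N$ is large. Write $e(x)=e^{2\pi ix}$. With $\eta$ as in \eqref{e:incidence}, note that
\begin{equation}\label{e:r0}
\frac1{r_0}=\frac12+\frac1{2(2D-1)},\qquad N^{D+1}\eta^{1/r_0}=N^{1/r_0'}(|E||F|)^{1/r_0}.
\end{equation}
Trivially, $I(E,F)\le N\min(|E|,|F|)$.

Let $\B=\Z^d\cap\prod_j[-CN^{k_j},CN^{k_j}]$, where the integer $C=C(\gamma)$ is so large that $\gamma(n)\in\B$ for $1\le n\le N$. Let $\B^*=\B+\B$. For subsets $E,F$ of $\B^*$ we have $\eta\ll1$. The first lemma passes from sets to functions.

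\begin{lemma}\label{l:sets}
Let $K\ge0$ be supported on $\B$, and let $1<r\le2$. Let $K_{i,j}$ be the largest value of $\langle K*\one_E,\one_F\rangle$ over $E,F\subset\B^*$ with $|E|\le2^i$ and $|F|\le2^j$. Then
\[
\|K*f\|_{\ell^{r'}}\ll\|f\|_{\ell^r}\sum_{1\le 2^i,2^j\le|\B^*|}2^{-(i+j)/r}K_{i,j}.
\]
\end{lemma}

\begin{proof}
If $f\ge0$ is supported on $\B^*$ and $\|f\|_{\ell^r}=1$, its $m$th largest value is at most $m^{-1/r}$. So $f\le\sum_i2^{-i/r}\one_{E_i}$, with $|E_i|\le2^i\le|\B^*|$. This bounds $\langle K*f,g\rangle$ for $f,g\in\ell^r$ supported on one translate of $\B^*$. In general, tile $\Z^d$ by translates $\B+v$, so that
\[
\langle K*f,g\rangle=\sum_v\langle K*(f\one_{\B+v}),g\one_{\B^*+v}\rangle .
\]
Now use Cauchy--Schwarz, the inclusion $\ell^r\subset\ell^2$, and the bounded overlap of the sets $\B^*+v$.
\end{proof}

Suppose that $\tilde\gamma=v+T\gamma$, with $v\in\Z^d$ and $T$ a nonsingular integer matrix. Split $\Z^d$ into cosets of $T\Z^d$. A weighted average along $\tilde\gamma$ then becomes a direct sum of copies of the same average along $\gamma$. So the two have equal $\ell^r\to\ell^s$ norms for $r\le s$. We call this \emph{affine invariance}. It shows, for instance, that our theorems extend to integer valued polynomials. The next lemma is a form of the projection argument of \cite{HKLMY}.

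\begin{lemma}\label{l:lift}
Fix $N$ and $t\ge1$. Suppose that the moment curve of degree $k$ satisfies
\[
I(E,F)\le C_1N^{D+1}\eta^{\frac12+\frac1{2t}}+C_2(|E|+|F|)
\]
for all finite sets. Then every curve of degree $k$ satisfies the same bound, with its own $D$ and $\eta$, up to a factor depending only on $k$.
\end{lemma}

\begin{proof}
Append to $\gamma$ the monomials $n^j$ of the missing degrees $1\le j<k$. The resulting curve $\tilde\gamma$ has the form $v+T\Gamma$. It satisfies the stated bound, as we see by summing over the cosets of $T\Z^k$, because the exponent of $\eta$ is at least $1/2$. Apply this bound to
\[
\tilde E=E\times\prod_{j\text{ missing}}[1,N^j],\qquad \tilde F=F\times\prod_{j\text{ missing}}[1,2N^j].
\]
Up to constants, $\eta$ is unchanged, while $I(E,F)$, $N^{D+1}$, $|E|$ and $|F|$ are all multiplied by $\prod_{j\text{ missing}}N^j$.
\end{proof}

We will use the divisor bound in this form. If $\psi$ is a polynomial map with integer coefficients, of degree between $2$ and $k$, and $0<|v|\ll N^k$, then
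\begin{equation}\label{e:divisor}
\#\{(n,n')\in\Z^2:\psi(n)-\psi(n')=v\}\ll N^\epsilon ,
\end{equation}
uniformly in the coefficients of $\psi$. Indeed, $n-n'$ divides a nonzero coordinate of $v$, and once $n-n'$ is fixed, $n'$ is a root of a nonconstant polynomial.

The following pigeonhole lemma is standard.

\begin{lemma}\label{l:regular}
Let $\mathcal P_1,\dots,\mathcal P_m$ be partitions of a finite nonempty set $G$, and put $\lambda=(1+\log_2|G|)^m$. There is $G'\subset G$, with $|G'|\ge|G|/(2\lambda)$, such that for each $i$, the sizes of the nonempty cells of $\mathcal P_i$ in $G'$ agree up to a factor $4m\lambda$.
\end{lemma}

\begin{proof}
There are numbers $s_i$ and a set of at least $|G|/\lambda$ elements whose $\mathcal P_i$-cells have size in $[s_i,2s_i)$, for every $i$. This set meets at most $|G|/s_i$ cells of $\mathcal P_i$. Delete from it, repeatedly, any $\mathcal P_i$-cell with fewer than $s_i/(2m\lambda)$ remaining elements. At most $|G|/(2\lambda)$ elements are deleted.
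\end{proof}

We turn to entropy. Write $\Ent(X)$ for the Shannon entropy of a finitely valued random variable, and $\Ent(X\mid Y)$ for conditional entropy. The vectors
\[
v_j(a):=\Gamma^{(j)}(a)/j!,\qquad 1\le j\le k,
\]
form a unitriangular basis of $\Z^k$ for each $a\in\Z$. For a prime $p$ and $\rho\in\Fp$, let $V_j(\rho)\subset\Fp^k$ be the span of $v_1(\rho),\dots,v_j(\rho)$. The next lemma is a Brascamp--Lieb inequality, a finite field analogue of one used in \cite{BDG}. That such inequalities can be tested on subspaces is known, see \cite{CDKSY}. We include a proof by the familiar doubling argument.

\begin{lemma}\label{l:BL}
Let $p>k$, let $M=k^3$, and let $\rho_1,\dots,\rho_M\in\Fp$ be distinct. For $0\le j<k$, and any random variable $Z$ in $\Fp^k$,
\[
\frac1M\sum_{m=1}^M\Ent\bigl(Z\bmod V_j(\rho_m)\bigr)\ge\frac{k-j}k\,\Ent(Z).
\]
\end{lemma}

\begin{proof}
We can assume $j\ge1$. Let $\Phi(Z)$ be the right side minus the left side. Among the distributions that maximize $\Phi$, take $Z$ of largest entropy, and let $Z'$ be an independent copy. For any linear map $\pi$,
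\[
2\Ent(\pi Z)\ge\Ent(\pi(Z+Z'))+\Ent(\pi Z\mid Z+Z'),
\]
with equality if $\pi$ is the identity. Hence $2\Phi(Z)$ is at most $\Phi(Z+Z')$ plus an average of values of $\Phi$. So $Z+Z'$ is a maximizer too, and $\Ent(Z+Z')\le\Ent(Z)$. By strict concavity of entropy, the variables $Z+z$, for $z$ in the support of $Z$, all have the same law. That is, $Z$ is uniform on a coset of a subspace $S$.

Let $w=\dim S$. If $w$ is $0$ or $k$, then $\Phi(Z)=0$. Otherwise, take a basis $\xi_1,\dots,\xi_{k-w}$ of $S^\perp$ for which the polynomials $\xi_i\cdot\Gamma'$ have distinct degrees. As $p>k$, their Wronskian is a nonzero polynomial, of degree less than $k^2$. If it does not vanish at $\rho$, then $S\oplus V_{k-w}(\rho)=\Fp^k$. In that case the image of $S$ modulo $V_j(\rho)$ has dimension
\[
\min(w,k-j)\ge\frac{w(k-j)}{k-1}.
\]
This applies to a proportion at least $(k-1)/k$ of the $\rho_m$. So $\Phi(Z)\le0$.
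\end{proof}

\section{Incidences}\label{s:inc}

\subsection{Control of the Moment Curve}

In this subsection $\gamma=\Gamma$ and $D=k(k+1)/2$. Fix $0<\tau<1/4$, and let $N$ be large in terms of $k$ and $\tau$. Write $A\lesssim B$ if $A\le(\log N)^{C}B$ with $C=C(k,\tau)$, and $A\approx B$ if $A\lesssim B\lesssim A$. Constants written as $O(\cdot)$ depend only on $k$.

\begin{definition}
A \emph{graph} is a finite nonempty set $G\subset\Z^k\times\Z$. An element $(x,n)$ is an \emph{edge}, with \emph{label} $n$, \emph{left end} $x$ and \emph{right end} $x+\Gamma(n)$. The \emph{width} of $G$ is the diameter of its set of labels. Its average degrees are
\[
\alpha=\frac{|G|}{\#\{\text{right ends}\}},\qquad\beta=\frac{|G|}{\#\{\text{left ends}\}} .
\]
\end{definition}

Here is the inductive step.

\begin{lemma}\label{l:step}
Let $G$ have width at most $L\le N$, with $|G|\le N^{D+1}$ and $\alpha,\beta\ge N^\tau$. Then
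\begin{equation}\label{e:base}
|G|\gtrsim(\alpha\beta)^{(k+1)/2}.
\end{equation}
Moreover, there are an integer $q$ with $N^c\le q\le N^{\tau/2}$, where $c=c(k,\tau)>0$, and a graph $G'$ of width at most $L/q$ with $|G'|\le|G|$, whose average degrees satisfy $\alpha'\gtrsim\alpha/q$, $\beta'\gtrsim\beta/q$, and
\begin{equation}\label{e:step}
\frac{|G|}{(\alpha\beta)^{(D+1)/2}}\ge q^{-O(\tau)}\frac{|G'|}{(\alpha'\beta')^{(D+1)/2}} .
\end{equation}
\end{lemma}

\begin{proof}
We may replace $G$ by any subgraph with $\gtrsim|G|$ edges, since this lowers $\alpha$ and $\beta$ by at most a power of $\log N$. So by Lemma \ref{l:regular}, we can assume that all right ends have degree $\approx\alpha$, and all left ends have degree $\approx\beta$.

\smallskip\noindent\textbf{Step 1: The prime.}
Set
\[
\ell_0=\lceil1/\tau\rceil,\qquad\ell_1=\ell_0k^{\lceil2/\tau\rceil},\qquad R=N^{\tau/(4\ell_1)} .
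\]
The difference of two distinct labels has at most $4\ell_1/\tau$ prime factors in $(R,2R]$, and there are $\gtrsim R$ primes in this interval. By averaging, one of them, $p$, has the following property. The number of ordered pairs of edges with a common left end, and with labels congruent mod $p$, is $\lesssim|G|\beta/R$. The corresponding number for right ends is $\lesssim|G|\alpha/R$. (Equal edges are included, as $\alpha,\beta\ge R$.)

For $q=p^\ell$ and $0\le a<q$, let $T_a$ be the matrix with columns $q^jv_j(a)$, and let $\Lat_a=T_a\Z^k$. By Taylor's formula,
\begin{equation}\label{e:Taylor}
\Gamma(a+qm)=\Gamma(a)+T_a\Gamma(m).
\end{equation}
Given an edge $(x,n)$, let $a$ be the residue of $n$ mod $q$. Each of the data
\begin{equation}\label{e:data}
(x,a),\qquad(x+\Gamma(n),a),\qquad(a,\ x\bmod\Lat_a)
\end{equation}
defines a partition of $G$. Apply Lemma \ref{l:regular} to these partitions, for all $0\le\ell\le\ell_1$ at once, and call the resulting subgraph $G$ again. The degrees are still $\approx\alpha$ and $\approx\beta$, and the bounds on congruent pairs still hold.

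Let $(X,n)$ be a uniformly random edge, and $Y=X+\Gamma(n)$. The bound on congruent pairs says that $\mathbb E\sum_{\rho\in\Fp}\mathbb P(n\equiv\rho\mid X)^2\lesssim R^{-1}$. Hence
\begin{equation}\label{e:spread}
\mathbb E\max_{\rho\in\Fp}\mathbb P(n\equiv\rho\mid X)\lesssim R^{-1/2},
\end{equation}
and likewise for $Y$. Write $[\,\cdot\,]_i$ for reduction mod $p^i$, and set
\[
h(i)=\Ent([n]_i\mid X)+\Ent([n]_i\mid Y).
\]

\smallskip\noindent\textbf{Step 2: Paths.}
We claim that for all $i\ge1$,
\begin{equation}\label{e:paths}
\Ent([X]_i)+\Ent([Y]_i)\ge k\,h(i)-O(1).
\end{equation}
This is an entropy version of Christ's path counting \cite{Christ}. Let $X_0$ have the law of $X$, and walk for $k$ steps, each time along a uniformly chosen edge at the current vertex. The vertices $X_0,\dots,X_k$ are alternately left and right ends, and each edge of the walk is uniform in $G$. If the labels are $n_1,\dots,n_k$, then
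\begin{equation}\label{e:walk}
X_k-X_0=\Gamma(n_1)-\Gamma(n_2)+\dots\pm\Gamma(n_k).
\end{equation}
By \eqref{e:spread} and the Markov property, the labels are distinct mod $p$ outside an event of probability $\lesssim R^{-1/2}$.

The Jacobian of \eqref{e:walk} is $\pm k!\prod_{j<j'}(n_j-n_{j'})$, so solutions with distinct labels mod $p$ are nonsingular. For a given left side, B\'ezout's theorem allows at most $k!$ nonsingular solutions mod $p$. By Hensel's lemma, each has just one lift to a solution mod $p^i$. The exceptional event contributes $o(1)$ to the entropy, as a label has at most $N+1$ values. Therefore
\[
\Ent\bigl([n_1]_i,\dots,[n_k]_i\bigm| X_0,[X_k]_i\bigr)=O(1).
\]
By the chain rule and the Markov property,
\[
\Ent([X_k]_i)+O(1)\ge\Ent\bigl([n_1]_i,\dots,[n_k]_i\bigm| X_0\bigr)\ge\sum_{j=1}^k\Ent([n_j]_i\mid X_{j-1}).
\]
Add to this the same inequality for the walk that starts from $Y$. The result is \eqref{e:paths}.

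If $p^i>N$, then $e^{h(i)}\approx\alpha\beta$. The left side of \eqref{e:paths} is always at most $\log(|G|^2/\alpha\beta)$. This proves \eqref{e:base}.

\smallskip\noindent\textbf{Step 3: The number of pieces.}
Let $1\le\ell\le\ell_1$ and $q=p^\ell$. Let $a$ be the residue of the random label $n$ mod $q$, and let $W=X\bmod\Lat_a$. We claim that
\begin{equation}\label{e:pieces}
\Ent(a,W)\ge\Ent(a\mid X)+\frac1k\sum_{j=1}^k\Ent([X]_{j\ell})-O(\log p).
\end{equation}
The difficulty is that the lattice $\Lat_a$ is correlated with $X$. We proceed one digit at a time, so that only $\rho=[n]_1$ matters. The idea is that of Guth's proof of the multilinear Kakeya inequality \cite{Guth}.

For $0\le i\le k\ell$, let $W_i$ be the class of $X$ modulo
\[
\Lat_a+p^i\Z^k=\bigoplus_{j=1}^kp^{\min(j\ell,i)}\,\Z\, v_j(a).
\]
Thus $W_0$ is trivial, and $W_{k\ell}=W$. Let $Z_i\in\Fp^k$ be the vector of $i$th digits of $X$ in base $p$, so that $[X]_i$ is equivalent to the pair $([X]_{i-1},Z_i)$. For $(j-1)\ell<i\le j\ell$, put
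\[
\overline Z_i=Z_i\bmod V_{j-1}(\rho).
\]
The pair $([X]_{i-1},a)$ determines $W_{i-1}$. Given this pair, $W_i$ determines $\overline Z_i$. Indeed, if $p^{i-1}z\in\Lat_a+p^i\Z^k$, then the coordinates of $z$ along $v_j(a),\dots,v_k(a)$ are divisible by $p$. So
\[
\Ent(W\mid a)=\sum_{i=1}^{k\ell}\Ent(W_i\mid W_{i-1},a)\ge\sum_{i=1}^{k\ell}\Ent(\overline Z_i\mid[X]_{i-1},a).
\]

Next we replace $a$ by $\rho$ in the conditioning. Note that $\rho$ is a function of $a$, and $\overline Z_i$ is a function of $(Z_i,\rho)$. By the symmetry of mutual information,
\begin{align*}
\Ent(\overline Z_i\mid[X]_{i-1},\rho)-\Ent(\overline Z_i\mid[X]_{i-1},a)
&=\Ent(a\mid[X]_{i-1},\rho)-\Ent(a\mid[X]_{i-1},\overline Z_i,\rho)\\
&\le\Ent(a\mid[X]_{i-1},\rho)-\Ent(a\mid[X]_i,\rho).
\end{align*}
The sum over $i$ telescopes, and is at most $\Ent(a)-\Ent(a\mid X)+\log p$. Hence
\begin{equation}\label{e:digits}
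\Ent(a,W)\ge\Ent(a\mid X)+\sum_{i=1}^{k\ell}\Ent(\overline Z_i\mid[X]_{i-1},\rho)-\log p .
\end{equation}

Let $\vec\rho=(\rho_1,\dots,\rho_M)$ consist of $M=k^3$ copies of $\rho$, conditionally independent given $X$. By \eqref{e:spread}, they are distinct outside an event of probability $\lesssim R^{-1/2}$. Apply Lemma \ref{l:BL} to the law of $Z_i$, given $[X]_{i-1}$ and $\vec\rho$. For $(j-1)\ell<i\le j\ell$, we get
\begin{align*}
\Ent(\overline Z_i\mid[X]_{i-1},\rho)&\ge\frac1M\sum_{m=1}^M\Ent\bigl(Z_i\bmod V_{j-1}(\rho_m)\bigm|[X]_{i-1},\vec\rho\,\bigr)\\
&\ge\frac{k-j+1}k\,\Ent(Z_i\mid[X]_{i-1},\vec\rho\,)-o(1).
\end{align*}
By the chain rule, the sum over $i$ of the last line is $\frac1k\sum_{j=1}^k\Ent([X]_{j\ell}\mid\vec\rho\,)-o(1)$. Removing the conditioning on $\vec\rho$ costs at most $M\log p$. Together with \eqref{e:digits}, this proves \eqref{e:pieces}.

By \eqref{e:Taylor}, we have $Y\equiv X+\Gamma(a)\bmod\Lat_a$. So \eqref{e:pieces} also holds with $Y$ in place of $X$ on the right. Average the two inequalities, and use \eqref{e:paths}. This gives
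\begin{equation}\label{e:pieces2}
\Ent(a,W)\ge\frac12\Bigl(h(\ell)+\sum_{j=1}^kh(j\ell)\Bigr)-O(\log p).
\end{equation}

\smallskip\noindent\textbf{Step 4: The choice of $\ell$.}
The ratio $\mu(\ell)=h(\ell)/(\ell\log p)$ lies in $[0,2]$. Start with $\ell=\ell_0$, and replace $\ell$ by $j\ell$ whenever $\mu(j\ell)<\mu(\ell)-\tau$ for some $j\le k$. This can happen at most $2/\tau$ times. We arrive at $\ell\in[\ell_0,\ell_1]$ with $\mu(j\ell)\ge\mu(\ell)-\tau$ for all $j\le k$. Then $q=p^\ell$ satisfies $R\le q\le N^{\tau/2}$ and $\log p\le\tau\log q$. Since $1+\dots+k=D$, the bound \eqref{e:pieces2} becomes
\begin{equation}\label{e:pieces3}
\Ent(a,W)\ge\frac{D+1}2\,h(\ell)-O(\tau\log q).
\end{equation}

Take any nonempty cell of the third partition in \eqref{e:data}. Its edges have the form $(x_0+T_ax',\,a+qm)$, with $x_0$ and $a$ fixed. Let $G'$ be the set of the corresponding pairs $(x',m)$. It has width at most $L/q$. By \eqref{e:Taylor}, two edges of $G'$ share a left or right end exactly when the original edges do. Each cell of the first two partitions in \eqref{e:data} lies within a cell of the third, and in each of the three partitions the cells have comparable sizes. So
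\[
|G'|\approx|G|e^{-\Ent(a,W)},\qquad\alpha'\approx\alpha e^{-\Ent(a\mid Y)},\qquad\beta'\approx\beta e^{-\Ent(a\mid X)} .
\]
Hence $\alpha'\gtrsim\alpha/q$, $\beta'\gtrsim\beta/q$, and $\alpha'\beta'\approx\alpha\beta e^{-h(\ell)}$. Now \eqref{e:step} follows from \eqref{e:pieces3}, as $q^\tau$ exceeds any fixed power of $\log N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:incidence}]
By Lemma \ref{l:lift}, we need only treat the moment curve. Let $G$ be the set of pairs counted by $I(E,F)$. We can assume that $|G|\ge N^\tau(|E|+|F|)>0$, so that $\alpha,\beta\ge N^\tau$. Put
\[
\theta=\frac{k^2+1}2=D+1-\frac{k+1}2 .
\]
It suffices to show that
\begin{equation}\label{e:goal}
|G|\ge N^{D+1-O(\tau)}\Bigl(\frac{\alpha\beta}{N^2}\Bigr)^\theta .
\end{equation}
Indeed, $\alpha\beta/N^2\ge(|G|/N^{D+1})^2/\eta$, and $\theta/(2\theta-1)=\frac12+\frac1{2k^2}$. So \eqref{e:goal} gives \eqref{e:incidence} when $\tau$ is small.

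As $\alpha,\beta\le N$, we can assume that $|G|\le N^{D+1}$. Apply Lemma \ref{l:step} repeatedly, as long as both average degrees are at least $N^{2\tau}$. The width shrinks by a factor at least $N^c$ each time, so there are at most $1/c$ steps. Let $Q$ be the product of the moduli used. The last graph $G_*$ has width at most $N/Q$, and $N^\tau\le\min(\alpha_*,\beta_*)<N^{2\tau}$. In particular, $Q\le N$. With $A=\alpha\beta$ and $A_*=\alpha_*\beta_*$, we have
\begin{equation}\label{e:AA}
A/A_*\lesssim Q^2,\qquad A_*\le2N^{2\tau}(N/Q).
\end{equation}
Use \eqref{e:step} at each step, and \eqref{e:base} for $G_*$. Since $\theta$ exceeds both $(D+1)/2$ and $(k+1)/2$, we can then use \eqref{e:AA}, to get
\begin{align*}
|G|&\ge N^{-O(\tau)}(A/A_*)^{(D+1)/2}A_*^{(k+1)/2}\\
&\ge N^{-O(\tau)}\,(A/A_*)^\theta Q^{D+1-2\theta}\cdot A_*^\theta(N/Q)^{\frac{k+1}2-\theta}.
\end{align*}
By the choice of $\theta$, the exponents of $Q$ and $N/Q$ are equal. This is \eqref{e:goal}.
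\end{proof}

\subsection{Curves of Degree Three}

If $k=3$ and $2D<k^2+1$, then $\gamma$ is a cubic polynomial, or a linear polynomial followed by a cubic. In these two cases $d\in\{1,2\}$ and $D=d+2$. We treat them by differencing modulo a prime, in the spirit of the work of Davenport and Vaughan on Waring's problem, see \cite{Vaughan}. The prime is found by the averaging argument behind Gallagher's larger sieve \cite{Gallagher}.

\begin{prop}\label{p:cubic}
For these curves, and $E,F\subset\B^*$, we have $I(E,F)\ll N^{D+1+\epsilon}\eta^{1/r_0}$.
\end{prop}

\begin{proof}
Write $I=I(E,F)$, $\alpha=I/|F|$ and $\beta=I/|E|$, and refer to the pairs counted by $I$ as edges. The claim is equivalent to
\begin{equation}\label{e:cubicgoal}
\alpha(\alpha\beta/N)^{D-1}\ll N^\epsilon|E| .
\end{equation}
We have $\alpha\le3|E|$ and $\beta\le N$. So \eqref{e:cubicgoal} holds if $\alpha\beta\ll N^{1+\epsilon}$, and in particular we can assume that $\alpha\ge16$.

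A \emph{column} is a line in $\Z^d$ in the direction of the last coordinate. Suppose that $d=2$. At most $\alpha/2$ columns contain more than $2|E|/\alpha$ points of $E$. Each point of $F$ is joined to a given column by at most one edge, so these columns carry at most $I/2$ edges. Delete them from $E$. If $d=1$, delete nothing. In both cases we have a set $E'\subset E$ with $I'=I(E',F)\ge I/2$, and with at most $2|E|\alpha^{1-d}$ points in each column.

For a prime $p$, divide $E'$ into \emph{cells}, according to the column and the residue mod $p$ of the last coordinate. Average over the primes $p\in(\alpha/8,\alpha/4]$, with weights $\log p$. The total weight is $\gg\alpha$, while the primes dividing a given nonzero integer of size $O(N^3)$ have weight $O(\log N)$. So we can fix $p$ for which the cells $C$ satisfy
\begin{equation}\label{e:cells}
\sum_C|C|^2\ll|E|+|E|^2\alpha^{-d}\log N .
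\end{equation}

Count the ordered pairs of distinct edges from $E'$ with a common end in $F$, and with labels congruent mod $p$. By Cauchy--Schwarz, there are at least
\[
\frac{(I')^2}{p|F|}-I'\ge I'\ge I/2
\]
of them. Such a pair has the form $(x,n)$, $(x',n+h)$, where $p\mid h$, $0<|h|<N$, and
\begin{equation}\label{e:difference}
x-x'=\gamma(n+h)-\gamma(n).
\end{equation}
There are $O(N/\alpha)$ choices of $h$. Fix one, and call $x,x'\in E'$ \emph{linked} if \eqref{e:difference} holds for some $n$. The last coordinate of the right side is a quadratic polynomial in $n$, with values divisible by $p$. The other coordinate, if present, is constant. So a linked pair arises from at most two values of $n$, and the cell $C$ of $x$ and the cell $C'$ of $x'$ determine each other.

By \eqref{e:divisor}, two distinct points of $C'$ are both linked to at most $O(N^\epsilon)$ points of $C$. By Cauchy--Schwarz, the number of linked pairs in $C\times C'$ is therefore
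\[
\ll|C|+N^\epsilon|C|^{1/2}|C'|\ll N^\epsilon\bigl(|C|^{3/2}+|C'|^{3/2}\bigr).
\]
Sum over the cells and over $h$, and use \eqref{e:cells}. We obtain
\[
I\ll\frac{N^{1+\epsilon}}\alpha\,|E|^{1/2}\Bigl(\sum_C|C|^2\Bigr)^{1/2}\ll\frac{N^{1+\epsilon}}\alpha\,|E|\bigl(1+|E|\alpha^{-d}\bigr)^{1/2}.
\]
Hence either $\alpha\beta\ll N^{1+\epsilon}$, or $\alpha^d(\alpha\beta/N)^2\ll N^\epsilon|E|$. The second bound also implies \eqref{e:cubicgoal}, because $\alpha\beta/N\le\alpha$ and $D-1=d+1$.
\end{proof}

\section{The High and Low Parts}\label{s:HiLo}

In this section $\gamma$ is either the moment curve, in which case $t:=k^2+1$, or a cubic polynomial, in which case $t:=5$. In both cases $t\le2D-1$. Let $\kappa=\kappa(k)>0$ be small, and put $z=N^\kappa$. We allow a weight, in order to treat the integers and the primes together.

\begin{definition}\label{d:admissible}
A function $\nu:\Z\to[0,\infty)$ is \emph{admissible} if
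\[
\nu(n)=\sum_{u\in\Q/\Z}w(u)e(un),
\]
where $w(u)$ vanishes unless the denominator $m$ of $u$ is square free and at most $z^2$, and then $|w(u)|\le3^{\omega(m)}/\phi(m)$. Here $\omega(m)$ is the number of prime factors of $m$.
\end{definition}

The constant function $1$ is admissible. For any weight $\nu$, let $I_\nu(E,F)$ count the same pairs $(x,n)$ as $I(E,F)$, each with weight $\nu(n)$.

\begin{prop}\label{p:circle}
For admissible $\nu$ and finite sets $E,F$,
\[
I_\nu(E,F)\ll N^{D+1}\bigl(\eta^{\frac12+\frac1{2t}}+N^{-\kappa}\eta^{\frac12}\bigr).
\]
In particular, $I_\nu(E,F)\ll N^{D+1}\eta^{\frac12+\frac1{2t}}$ if $\eta\ge N^{-\kappa}$.
\end{prop}

We will write the multiplier $\frac1N\sum_{n\le N}\nu(n)e(\xi\cdot\gamma(n))$ as $\operatorname{Hi}(\xi)+\operatorname{Lo}(\xi)$, where
\begin{align}
\|\operatorname{Hi}\|_{L^\infty(\T^d)}&\ll N^{-\kappa},\label{e:Hi}\\
\|\operatorname{Lo}\|_{L^t(\T^d)}&\ll N^{-D/t}.\label{e:Lo}
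\end{align}
By Plancherel, the High part contributes $O(N^{-\kappa}(|E||F|)^{1/2})$ to $I_\nu/N$. By H\"older and Hausdorff--Young, the Low part contributes $O(N^{-D/t}(|E||F|)^{\frac12+\frac1{2t}})$. So these two estimates prove the Proposition.

Let $Q=N^{1/10}$. The \emph{major arcs} consist of the points $\xi=a+\zeta$, where $a\in(\Q/\Z)^d$ has order at most $Q$, and $|\zeta_j|\le QN^{-k_j}$ for all $j$. They are pairwise disjoint. Let $\Ga(a,u)$ be the mean value of the periodic function $e(a\cdot\gamma(n)+un)$. Define
\[
\operatorname{Lo}(a+\zeta)=\mathcal V(\zeta)\sum_uw(u)\Ga(a,u),\qquad\mathcal V(\zeta)=\int_0^1e(\zeta\cdot\gamma(Nx))\,dx
\]
on the major arcs, and $\operatorname{Lo}=0$ elsewhere.

\subsection{Control of the High Part}

We use Weyl's inequality in the following form, see \cite[Proposition 4.3]{GT12}. There is $C=C(k)$ such that, if $0<\delta\le1/4$ and
\[
\Bigl|\sum_{n\le N}e(\theta_1n+\dots+\theta_kn^k)\Bigr|\ge\delta N,
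\]
then for some $1\le q\le\delta^{-C}$, each $q\theta_j$ is within $\delta^{-C}N^{-j}$ of an integer.

\begin{proof}[Proof of \eqref{e:Hi}]
The multiplier equals $\sum_uw(u)S_u(\xi)$, where
\[
S_u(\xi)=\frac1N\sum_{n\le N}e(\xi\cdot\gamma(n)+un),\qquad\sum_u|w(u)|\le\sum_{m\le z^2}3^{\omega(m)}\ll z^3 .
\]
Suppose that $w(u)\ne0$ and $|S_u(\xi)|\ge z^{-4}$, and take $q$ from Weyl's inequality. Multiply $q$ by the denominator of $u$ for the moment curve, or by the absolute value of the leading coefficient for a cubic. We get $q'\ll z^{4C+2}$ such that each $q'\xi_j$ is within $z^{4C+2}N^{-k_j}$ of an integer. For small $\kappa$, this places $\xi$ in a major arc. So the multiplier is $O(z^{-1})$ off the major arcs.

Let $\xi=a+\zeta$ be in a major arc. The function $e(a\cdot\gamma(n)+un)$ has a period at most $Qz^2$, and $e(\zeta\cdot\gamma(x))$ has total variation $O(Q)$ on $[0,N]$. Splitting into residue classes gives
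\[
S_u(\xi)=\Ga(a,u)\mathcal V(\zeta)+O(Q^2z^2/N).
\]
So $\operatorname{Hi}(\xi)\ll Q^2z^5/N\ll z^{-1}$.
\end{proof}

\subsection{Control of the Low Part}

For the moment curve of degree $k\ge3$, we need the convergence of the singular series and singular integral in Tarry's problem. These are theorems of Hua, and of Arkhipov, Chubarikov and Karatsuba \cite[Theorems 2.4 and 1.3]{ACK}. For each even integer $m>D+2$,
\begin{equation}\label{e:Tarry}
\sum_{a\in(\Q/\Z)^k}|\Ga(a,0)|^m<\infty,\qquad\int_{\mathbb R^k}\Bigl|\int_0^1e(\zeta\cdot\Gamma(x))\,dx\Bigr|^md\zeta<\infty .
\end{equation}
The interval $(D+2,k^2+1]$ contains an even integer, so \eqref{e:Tarry} holds with $m=t$.

\begin{proof}[Proof of \eqref{e:Lo}]
First, $\int_{\mathbb R^d}|\mathcal V|^t\ll N^{-D}$. For the moment curve, this is \eqref{e:Tarry} after rescaling. For a cubic, it follows from van der Corput's bound $\mathcal V(\zeta)\ll(1+N^3|\zeta|)^{-1/3}$.

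It remains to show that $\sum_a|\sum_uw(u)\Ga(a,u)|^t\ll1$. Split $a=\sum_pa_p$ and $u=\sum_pu_p$ into components of prime power order. By the Chinese Remainder Theorem, $\Ga(a,u)=\prod_p\Ga(a_p,u_p)$. Hence
\[
\Bigl|\sum_uw(u)\Ga(a,u)\Bigr|\le\prod_p\Phi_p(a_p),\qquad\Phi_p(a):=|\Ga(a,0)|+\frac3{p-1}\sum_{j=1}^{p-1}|\Ga(a,j/p)| .
\]
Note that $\Phi_p(0)=1$. So it is enough to prove $\sum_p\Sigma_p<\infty$, where $\Sigma_p$ is the sum of $\Phi_p(a)^t$ over the nonzero $a$ whose order is a power of $p$.

For the moment curve, $\Ga(a,u)=\Ga(a+(u,0,\dots,0),0)$. On the elements of $p$-power order, write $|\Ga(\cdot,0)|=\one_{\{0\}}+g_p$. Minkowski's inequality gives
\[
\Sigma_p^{1/t}\le3(p-1)^{\frac1t-1}+4\|g_p\|_{\ell^t},
\]
and $\sum_p\|g_p\|_{\ell^t}^t<\infty$ by \eqref{e:Tarry}.

For a cubic, let $a$ have order $p^j$, and let $pu=0$. Then $\Ga(a,u)\ll p^{-1/2}$ if $j=1$, by Weil's bound, and $\Ga(a,u)\ll p^{-j(1/3-\epsilon)}$ in general, by Hua's bound \cite[Theorem 7.1]{Vaughan}. Since $t=5$,
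\[
\Sigma_p\ll p^{-3/2}+\sum_{j\ge2}p^{-j(2/3-\epsilon)}\ll p^{-5/4}. \qedhere
\]
\end{proof}

\section{Proof of the Main Inequalities}\label{s:proof}

\subsection{The Critical Index}

The norm of $A_N$ is $1$ on $\ell^1$ and on $\ell^\infty$, and at most $k/N$ from $\ell^1$ to $\ell^\infty$. The point $(1/r_0,1/r_0')$ divides the region $r\le s$ into three triangles, on each of which one term of \eqref{e:B} is the largest. By Riesz--Thorin interpolation, the upper bound in Theorem \ref{t:main} follows from
\begin{equation}\label{e:critical}
\|A_N\|_{\ell^{r_0}\to\ell^{r_0'}}\ll N^{-1/r_0}.
\end{equation}
The first part of Theorem \ref{t:cubic} follows from \eqref{e:critical} with a loss of $N^\epsilon$.

\begin{proof}[Proof of Theorem \ref{t:main}]
Let $t=k^2+1$. We first claim that
\begin{equation}\label{e:noloss}
I(E,F)\ll N^{D+1}\eta^{\frac12+\frac1{2t}}+N^\epsilon(|E|+|F|).
\end{equation}
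For the moment curve, this follows from Proposition \ref{p:circle} if $\eta\ge N^{-\kappa}$. It follows from Theorem \ref{t:incidence} if $\eta<N^{-\kappa}$, since $t>k^2$. Lemma \ref{l:lift} extends it to all curves of degree $k$.

Write $r=r_0$ and $I=I(E,F)$. We deduce that there is $c>0$ such that, for $E,F\subset\B^*$,
\begin{equation}\label{e:gain}
I\ll N^{1/r'}(|E||F|)^{1/r}(\eta^c+N^{-c})+\min(|E|,N|F|)+\min(|F|,N|E|).
\end{equation}
Our hypothesis says that $t<2D-1$. So by \eqref{e:r0}, the first term of \eqref{e:noloss} is acceptable. Otherwise, we can assume by symmetry that $I\ll N^\epsilon|E|$. There are two cases.

\smallskip\noindent\textbf{Case 1:} $|F|\ge N^{1/3}$. As $I\le N|F|$, we have
\[
I\ll(N^\epsilon|E|)^{1/r}(N|F|)^{1/r'}\le N^{1/r'}(|E||F|)^{1/r}\cdot N^\epsilon|F|^{-1/(2D-1)} .
\]
The last factor is at most $N^{-c}$, for small $\epsilon$.

\smallskip\noindent\textbf{Case 2:} $|F|<N^{1/3}$. By \eqref{e:divisor}, two distinct points of $F$ have $O(N^\epsilon)$ common neighbors in $E$. Also, $\gamma$ takes each value at most $k$ times. Hence
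\[
I\ll|E|+N^\epsilon|F|^2\ll|E|+N^{1/2}|F| .
\]
If $I\ll|E|$, then $I\ll\min(|E|,N|F|)$. Otherwise $I\ll(N^\epsilon|E|)^{1/r}(N^{1/2}|F|)^{1/r'}$, which again saves a power of $N$. This proves \eqref{e:gain}.

\smallskip
Insert \eqref{e:gain} into Lemma \ref{l:sets}, with $K$ the kernel of $NA_N$. The first term contributes
\[
\ll N^{1/r'}\sum_{1\le2^i,2^j\ll N^D}\bigl((2^{i+j}/N^{2D})^c+N^{-c}\bigr)\ll N^{1/r'} .
\]
Since $r<2$, each of the other two contributes at most a multiple of
\[
\sum_{j\ge0}2^{-j/r}\sum_{i\ge0}2^{-i/r}\min(2^i,N2^j)\ll\sum_{j\ge0}2^{-j/r}(N2^j)^{1/r'}\ll N^{1/r'} .
\]
Dividing by $N$ gives \eqref{e:critical}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:cubic}, first part]
By \eqref{e:r0} and Lemma \ref{l:sets}, it suffices to have
\begin{equation}\label{e:restricted}
I(E,F)\ll N^{D+1+\epsilon}\eta^{1/r_0},\qquad E,F\subset\B^* .
\end{equation}
Suppose that $k^2\le2D-1$. The first term of \eqref{e:incidence} is then acceptable, as $\eta\ll1$. If instead $I(E,F)\ll N^\epsilon|E|$, then $I(E,F)\ll N^\epsilon|E|^{1/r_0}(N|F|)^{1/r_0'}$, which is enough by \eqref{e:r0}. The term $|F|$ is symmetric. The remaining curves of degree three are covered by Proposition \ref{p:cubic}.
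\end{proof}

\subsection{Scale Free Estimates, and the Primes}

Let $\gamma$ be the moment curve or a cubic polynomial.

\begin{lemma}\label{l:weights}
Let $0\le\psi(n)\ll\log N$ for $1\le n\le N$. Suppose that $\psi\ll\nu$ outside a set of $O(N^{1/2})$ integers, where $\nu$ is admissible. Then for $r_0<r\le2$,
\[
\Bigl\|\frac1N\sum_{n\le N}\psi(n)f(\cdot-\gamma(n))\Bigr\|_{\ell^{r'}}\ll N^{-D(\frac1r-\frac1{r'})}\|f\|_{\ell^r}.
\]
\end{lemma}

\begin{proof}
Fix $r_0<r_1<r$, and let $E,F\subset\B^*$. The exceptional integers contribute $O(N^{1-\kappa}(|E||F|)^{1/2})$ to $I_\psi(E,F)$. So $I_\psi$ obeys the bound of Proposition \ref{p:circle}. Since $t\le2D-1$, this gives
\[
I_\psi(E,F)\ll N^{D+1}\eta^{1/r_1}
\]
when $\eta\ge N^{-\kappa}$. When $\eta<N^{-\kappa}$, the same bound follows from \eqref{e:restricted}, with $\epsilon$ small. The sum in Lemma \ref{l:sets} is now geometric, and is $O(N^{D+1-2D/r})$.
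\end{proof}

The choice $\psi=1$, and interpolation with the trivial bounds on $\ell^1$ and $\ell^\infty$, completes the proof of Theorem \ref{t:cubic}.

\begin{proof}[Proof of Theorem \ref{t:primes}]
Take $-y<b\le0$, and put $M=\lceil N/y\rceil$. Then $\log N\ll_\delta\log M$, and we can assume that $M$ is large. By \eqref{e:Taylor}, the curve $m\mapsto\Gamma(b+ym)$ is an affine image of $\Gamma$. So by affine invariance, it suffices to apply Lemma \ref{l:weights}, at scale $M$, to the weight
\[
\psi(m)=\frac{\phi(y)}y\Lambda(b+ym)\one_{b+ym<N}.
\]
For a cubic, $y=1$ and no change of variables is needed.

The majorant is the Selberg sieve, expanded in Ramanujan sums $c_q$, as in \cite{RR,GT06}. With $z=M^\kappa$, set
\[
\nu(m)=\frac1S\Biggl(\sum_{\substack{q\le z\\(q,y)=1}}\frac{\mu(q)}{\phi(q)}c_q(b+ym)\Biggr)^2,\qquad S=\sum_{\substack{q\le z\\(q,y)=1}}\frac{\mu(q)^2}{\phi(q)}\ge\frac{\phi(y)}y\log z .
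\]
Here $\mu$ is the M\"obius function, and the lower bound for $S$ is classical. If $b+ym$ has no prime factor up to $z$, then $c_q(b+ym)=\mu(q)$ throughout the sum, so that $\nu(m)=S\gg_\delta\psi(m)$. There are only $O(z\log N)$ other $m$ with $\psi(m)\ne0$.

To see that $\nu$ is admissible, expand the square as a sum over $q_1$ and $q_2$. Use multiplicativity, and the identity $c_p^2=(p-1)+(p-2)c_p$. The resulting multiples of $c_q$ correspond to the factorizations $q=d_1d_2d_3$, $q_1=gd_1d_3$, $q_2=gd_2d_3$, with $gq$ square free. Apart from the factor $1/S$, such a term has a coefficient of absolute value
\[
\frac{\phi(g)\prod_{p\mid d_3}(p-2)}{\phi(g)^2\phi(d_1)\phi(d_2)\phi(d_3)^2}\le\frac1{\phi(g)\phi(q)} .
\]
The sum of $1/\phi(g)$ is at most $S$. So the coefficient of $c_q(b+ym)$ in $\nu$ is at most $3^{\omega(q)}/\phi(q)$ in absolute value, and $q\le z^2$. As $(q,y)=1$, the frequencies of $m\mapsto c_q(b+ym)$ are the fractions with denominator $q$, each with a coefficient of modulus one. Hence $\nu$ is admissible.

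For sharpness, take $y=1$ and $f=\one_{\{0\}}$. The left side is then $\gg(\log N/N)^{1/r}$, while $D(\frac1r-\frac1{r'})\ge\frac1r$ for $r\le r_0$.
\end{proof}

\subsection{Fractional Integrals}

\begin{proof}[Proof of Theorem \ref{t:fractional}]
For $f\ge0$ we have $J_\sigma f\ge N^{1-\sigma}A_Nf$. Testing on a box gives the first condition in \eqref{e:frac}. The other two say that the kernel belongs to $\ell^s$ and to $\ell^{r'}$. So all three are necessary.

Conversely, $J_\sigma f\ll\sum_{j\ge0}2^{j(1-\sigma)}A_{2^j}f$ for $f\ge0$. If all the inequalities in \eqref{e:frac} are strict, this series converges in operator norm, by Theorem \ref{t:main} or \ref{t:cubic}.

The points with equality in the first condition form an open segment, possibly empty. On it,
\[
0<D\Bigl(\frac1r-\frac1s\Bigr)=1-\sigma<\min\Bigl(\frac1r,\frac1{s'}\Bigr),
\]
so the segment lies in the interior of $\mathcal T_D$. We use Bourgain's summation argument \cite{Bourgain}. For small $\delta>0$, the scale free bound holds at both points $(\frac1r\pm\delta,\frac1s)$. Hence
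\[
2^{j(1-\sigma)}\langle A_{2^j}\one_E,\one_F\rangle\ll|E|^{1/r}|F|^{1/s'}\min\Bigl(\frac{|E|}{2^{jD}},\frac{2^{jD}}{|E|}\Bigr)^\delta .
\]
Summing over $j$ shows that $J_\sigma$ has restricted weak type $(r,s)$ at every point of the segment. As $r<s$, Marcinkiewicz interpolation along the segment gives the strong type bound.
\end{proof}

\begin{remark}
For the moment curve, the estimate \eqref{e:restricted} has a second, short proof from Vinogradov's mean value theorem \cite{BDG,Wooley}. That theorem says that $\sum_{i=1}^{2D}(-1)^i\Gamma(n_i)=0$ has $O(N^{D+\epsilon})$ solutions with $1\le n_i\le2N$. The system is translation invariant, so there are $O(N^{D-1+\epsilon})$ solutions in $[1,N]$ with a prescribed $n_1$. Hence the incidence graph has $O(N^{D-1+\epsilon}I)$ closed walks of length $2D$. Its largest eigenvalue is at least $I/\sqrt{|E||F|}$, so $I^{2D-1}\ll N^{D-1+\epsilon}(|E||F|)^D$. This argument has no power to spare, and does not give Theorem \ref{t:main}.
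\end{remark}

\begin{remark}
We have not proved the improving conjecture for a single polynomial of degree $k\ge4$. There, Theorem \ref{t:incidence} has the exponent $k^2$ where $2k-1$ is needed. For a single cubic, we do not know whether the factor $N^\epsilon$ can be removed at $r=5/3$.
\end{remark}

\end{document}
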